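# Complete embedded minimal surfaces in convex domains of $\mathbb R^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every convex domain in $\mathbb R^3$ contains a complete, properly embedded minimal surface (Theorem 1.1). In particular, there are complete embedded minimal surfaces in the unit ball, which answers a question of Yau. The proof has two parts. Using period domination, we approximate a smooth embedded surface by a minimal surface whose ends are nearly tangent to the level sets of a convex function and can be ordered by how they intersect (Theorem 3.1). We then remove the intersections one curve at a time by a desingularization theorem that requires no symmetry (Theorem 4.1).

## 1. Introduction

### 1.1. A summary of the main results

A surface in $\mathbb R^3$ is *minimal* if its mean curvature vanishes, and *complete* if every divergent path in it has infinite length. In 1965 Calabi conjectured that a complete minimal surface cannot be bounded, and that a nonflat one cannot even lie in a slab [Ca]. Both statements fail for immersed surfaces, by the examples of Jorge and Xavier [JX] and Nadirashvili [N]. Yau asked whether bounded examples can be embedded [Y].

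Our main results are the following:

- complete properly embedded minimal surfaces exist in every convex domain (Theorem 1.1);
- smooth embedded surfaces can be approximated by minimal surfaces with ordered tangential ends (Theorem 3.1);
- a transverse double curve of a nondegenerate minimal surface can be replaced by a Scherk tower (Theorem 4.1).

### 1.2. Complete embedded minimal surfaces in convex domains

Let $\Omega\subset\mathbb R^3$ be a convex domain. Fix a smooth exhaustion function $\rho:\Omega\to\mathbb R$ with positive definite Hessian, and put $\Omega_a=\{\rho<a\}$. Approximation of embedded surfaces always means smooth approximation with multiplicity one.

**Theorem 1.1 (Complete properly embedded minimal surfaces).** *Every nonempty properly embedded minimal surface in $\Omega_a$ can be approximated, on compact subsets of $\Omega_a$, by complete minimal surfaces properly embedded in $\Omega$.*

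Start with a flat disc and take a connected component of the resulting surface. This gives the following.

**Corollary 1.2 (The embedded Calabi–Yau problem).** *There is a connected, complete minimal surface properly embedded in the open unit ball of $\mathbb R^3$. In particular, a complete embedded minimal surface need not be proper in $\mathbb R^3$.*

Complete proper *immersions* into convex domains were found by Martín and Morales [MM], and with arbitrary topology by Ferrer, Martín and Meeks [FMM]. Alarcón, Drinovec Drnovšek, Forstnerič and López [ADFL] controlled the conformal structure. Alarcón, Forstnerič and López [AFL] treated non-orientable surfaces; see [AF] for surfaces with symmetries. In these works embeddedness comes from general position, which is not available in $\mathbb R^3$.

For embedded surfaces the known results go in the opposite direction. Colding and Minicozzi [CM] proved that a complete embedded minimal surface of finite topology is proper in $\mathbb R^3$. Meeks, Pérez and Ros [MPR] extended this to finite genus and countably many ends. See [AMT] for recent work in higher dimension.

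The surfaces in Corollary 1.2 therefore have infinite topology. Their existence is predicted by the embedded Calabi–Yau conjectures of Martín, Meeks, Nadirashvili, Pérez and Ros (see [MP, FMM]). Those conjectures also specify which topological types occur, a question we do not address. We know of no earlier complete embedded minimal surface that is not proper in $\mathbb R^3$.

### 1.3. Approximation and desingularization

We take two ideas from [AFL]. The first is to deform Weierstrass data on a fixed Riemann surface and restore the periods by a period dominating family. The second, which goes back to [N], is to extend a surface in directions tangent to the level sets of $\rho$. Raising $\rho$ by $\Delta$ then requires a path of length about $\sqrt\Delta$.

In [AFL] the extension is made by a Riemann–Hilbert problem, which gives no control of self-intersections. We use many small ends instead. They can be ordered so that adding them one at a time never creates a triple point. A lower bound for the length of all paths in the *image* of the immersion then survives the desingularization.

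Replacing a distributed source by many poles is Runge's device; Donaldson [D] used it in a nonlinear setting. Scherk towers were used to desingularize planes by Traizet [T] and coaxial catenoids by Kapouleas [K1]. A general desingularization theorem was announced by Kapouleas [K2]. We know of no published proof of the statement we need, so we give one.

## 2. Preliminaries

### 2.1. The spinor representation

For $\psi=(u,v)\in\mathbb C^2$ put
$$J\psi=(-\bar v,\bar u),\qquad q(\psi)=\big(u^2-v^2,\ i(u^2+v^2),\ 2uv\big),\qquad n(\psi)=q(\psi,J\psi),$$
where $q(\cdot,\cdot)$ is the polarization of $q$. The map $J$ is antilinear, $J^2=-1$, and $q(J\psi)=-\overline{q(\psi)}$. The vectors $\operatorname{Re}q(\psi)$, $\operatorname{Im}q(\psi)$, $n(\psi)$ are real and orthogonal, of length $|\psi|^2$. If $\psi\ne0$, then $q(\psi,\xi)$ is real exactly when $\xi\in\mathbb RJ\psi$.

Let $Y$ be a conformal immersion of a compact bordered Riemann surface $M$. For a suitable nowhere vanishing holomorphic $1$-form $\theta$ we have $dY=\operatorname{Re}(q(\psi)\theta)$ with $\psi:M\to\mathbb C^2\setminus\{0\}$. Indeed, the sign ambiguity of $\psi$ is removed by multiplying $\theta$ by a holomorphic function with suitable winding numbers. We use local coordinates with $dz=\theta$. The form $\operatorname{Re}(q(\psi)\theta)$ is closed if and only if
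$$\psi_{\bar z}=UJ\psi\quad\text{with $U$ real}.$$
The function $U$ vanishes exactly where the mean curvature does (see [Ta]).

If $\psi=a/(z-p)+b+O(z-p)$ is meromorphic, then $q(\psi)$ has residue $2q(a,b)$ at $p$. Hence
$$\text{the real period around $p$ vanishes if } a\in\mathbb RJb. \tag{2.1}$$

### 2.2. The Jacobi operator

Let $H$ be the trace of the second fundamental form $A$, and let $L=\Delta+|A|^2+\operatorname{Ric}(\nu,\nu)$ be its linearization. On one-sided surfaces $L$ acts on normal sections. In this subsection every component of a surface has boundary.

A compact minimal immersion is *nondegenerate* if $L$ has trivial Dirichlet kernel. Dirichlet eigenvalues depend strictly monotonically on the domain. So nondegeneracy can be achieved by removing an arbitrarily thin collar.

**Lemma 2.1 (General position).** *Let $X:M\to\mathbb R^3$ be a nondegenerate minimal immersion, and let $K$ be a compact set of pairs of distinct interior points. Then $X$ can be smoothly approximated by minimal immersions all of whose double points in $K$ are transverse.*

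*Proof.* Let $x\neq x'$ be interior points. There is a Jacobi field with $u(x)\ne0=u(x')$. Otherwise a nontrivial combination of the Green functions at $x$ and $x'$ would have zero Cauchy data on $\partial M$, contrary to unique continuation.

By the implicit function theorem, nearby minimal graphs are parametrized by their boundary values. Thus there is a finite-dimensional family $X_\xi$ for which $(x,x',\xi)\mapsto X_\xi(x)-X_\xi(x')$ is transverse to $0$ near $K\times\{0\}$. Apply Sard's theorem. ∎

### 2.3. Scherk towers

For $0<\alpha<\pi/2$, Scherk's singly periodic minimal surface is
$$\mathcal S_\alpha=\Big\{\cos^2\!\alpha\,\cosh\frac{x_1}{\cos\alpha}-\sin^2\!\alpha\,\cosh\frac{x_2}{\sin\alpha}=\cos x_3\Big\}.$$
It is embedded and invariant under $x\mapsto-x$. It has four wings, with directions $e_j=(\pm\cos\alpha,\pm\sin\alpha,0)$ and limit normals $n_j$.

Parametrize all the $\mathcal S_\alpha$ by one surface $\mathcal S$, through maps $x^\alpha$ that are smooth in $\alpha$ and commute with the period $2\pi e_3$. On the $j$-th wing we take
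$$x^\alpha=se_j+\zeta e_3+g_j(\alpha,s,\zeta)\,n_j,\qquad g_j=b_j(\alpha)+O(e^{-s}).$$
Extend $s$ to a periodic function $s\geq1$ on $\mathcal S$, and $\zeta$ to a function that increases by $2\pi$ over a period. Let $\chi_j$ be a cutoff function supported on the $j$-th wing and equal to $1$ for large $s$. A periodic function on $\mathcal S$, possibly depending on parameters, is *decaying* if each of its derivatives is $O(s^me^{-s})$ for some $m$.

The Gauss map $\nu=(\nu_1,\nu_2,\nu_3)$ identifies the quotient $\mathcal S_\alpha/2\pi$ conformally with the sphere minus four points of the equator. It carries the Jacobi operator $L_\alpha$ to a multiple of $\Delta_{S^2}+2$; compare [MR]. On the wings, $\nu_3\sim c\,e^{-s}\sin\zeta$ with $c\ne0$. The nodal domains of $\nu_3$ are the *cells* $k\pi\le x_3\le(k+1)\pi$, and each cell is mapped onto a hemisphere.

**Lemma 2.2.**

1. *If $f$ is decaying and $\int_{\mathcal S/2\pi}f\nu_3=0$, then $L_\alpha u=f$ has a solution $u=\sum_j\chi_j(A_js+B_j)+w$ with $w$ decaying. It can be chosen smoothly in parameters. Conversely, $\int\nu_3L_\alpha u=0$ for every $u$ of this form.*
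2. *On a cell, let $Q^0(u)=\int|\nabla u|^2-|A|^2u^2$. Then $Q^0(\nu_1,\cdot)=Q^0(\nu_2,\cdot)=0$. On the subspace $\{Q^0(\cdot,\nu_3)=0\}$ the form $Q^0$ is nonnegative, and it vanishes only on the span of $\nu_1,\nu_2,\nu_3$.*
3. *The renormalized area $\mathsf e(\alpha)=\lim_{R\to\infty}\big(\operatorname{Area}(\{s\le R\}/2\pi)-8\pi R\big)$ is negative.*

*Proof.* (1) By Green's formula, $\int\nu\,L_\alpha(\chi_js)=2\pi n_j$. The vectors $n_j$ span the horizontal plane, so we can choose $A_j$ such that $f-L_\alpha\sum A_j\chi_js$ is orthogonal to $\nu_1,\nu_2,\nu_3$. On the sphere the corresponding source lies in $L^p$ for $p<2$, so there is a continuous solution. Separation of variables on the wings gives its asymptotics. The converse is Green's formula again.

(2) On the hemisphere, $\nu_1$ and $\nu_2$ are Neumann eigenfunctions. The condition $Q^0(u,\nu_3)=0$ says that $u$ has mean zero on the equator. Expand $u$ in the longitude. For the nonzero modes the least Neumann eigenvalue is $2$, attained only by combinations of $\nu_1,\nu_2$. The zero mode vanishes on the equator, and the least Dirichlet eigenvalue is $2$, attained only by multiples of $\nu_3$.

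(3) The tangential divergence of $(x_1,x_2,0)$ is $1+\nu_3^2$. The divergence theorem gives $\mathsf e=-\int\nu_3^2$. ∎

## 3. Period domination and minimal surfaces with tangential ends

**Theorem 3.1 (Approximation with ordered tangential ends).** *Let $Y:M\to\mathbb R^3$ be a smooth embedding of a compact connected orientable surface with nonempty boundary. Suppose that the support $E$ of its mean curvature lies in the interior of $M$, that $Y(E)\subset\Omega$, and that $\rho\circ Y$ has no critical points on $E$. Let $B$ be a ball containing $Y(M)$, and let $\varepsilon>0$.*

*Then there are disjoint closed discs $D_j\ni p_j$ $(j=1,\dots,N)$ within $\varepsilon$ of $E$, twice punctured discs $P_j\subset D_j$, and a proper minimal immersion $X$ of $M_0\cup\bigcup P_j$, where $M_0=M\setminus\bigcup\mathring D_j$, with the following properties. We write $c_j=\partial D_j$.*

- (a) *$X|_{M_0}$ is an embedding. It is uniformly $\varepsilon$-close to $Y$, and $\varepsilon$-close in $C^1$ outside the $\varepsilon$-neighborhood of $E$.*
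- (b) *$X(P_j)\cap B$ lies within $\varepsilon$ of the plane $\Pi_j$ tangent to the level set of $\rho$ at $Y(p_j)$. At distance at least $\varepsilon$ from $Y(p_j)$, its tangent planes are $\varepsilon$-close to $\Pi_j$.*
- (c) *A circle divides $P_j$ into two parts, and $X$ is injective on each. Neither this circle nor $c_j$ contains a double point of $X|_{P_j}$. The curve $X(c_j)$ bounds an embedded disc that does not otherwise meet $X(P_j)$.*
- (d) *$X(P_j)\cap X(c_k)\cap B=\emptyset$ whenever $j<k$.*

### 3.1. The local model

Fix $b\in\mathbb C^2\setminus\{0\}$ with normal $\nu=n(b)/|b|^2$, and a unit vector $e\ne\pm\nu$. All statements below are uniform for $(b,e)$ in a compact set. Choose $\omega\in\mathbb R$ and $\phi\in(0,\pi/2)$ such that
$$e=\cos2\phi\;\nu+\sin2\phi\;V,\qquad V=\operatorname{Re}(e^{i\omega}q(b))/|b|^2 .$$
For small $\mu>0$ put $d=\mu e^{i\omega}$ and $\tau_+=\tan\phi$. Define $\tau_-=\cot\phi+O(\mu)$ by $2\mu(\tau_++\tau_-)=1-\tau_+\tau_-$.

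Since $\tau_+\tau_-\neq1$, the real linear system
$$a^\pm=2\mu\tau_\pm J\Big(b^\pm\pm\frac{a^\mp}{2d}\Big) \tag{3.1}$$
has a unique solution for all $b^+,b^-\in\mathbb C^2$. For $b^+=b^-=b'$, substitution shows that the solution is
$$a^\pm=\frac{\tau_\pm}{\tau_++\tau_-}\big(Jb'\mp\tau_\mp e^{i\omega}b'\big),\qquad a^++a^-=Jb'. \tag{3.2}$$

Take $b'=b$, and let $e^\pm$ be unit vectors along $n(a^\pm)$. We have $n(Jb+te^{i\omega}b)=|b|^2((t^2-1)\nu-2tV)$ for real $t$. It follows that
$$e=A^\pm e^\pm+B^\pm\nu,\qquad|A^\pm|\le C,\quad|B^\pm|\le C\mu. \tag{3.3}$$
By (2.1), the spinor $\psi_*=b+a^+/(w-d)+a^-/(w+d)$ has no real periods on $\mathbb C\setminus\{\pm d\}$. Let $X_*$ be its integral, with $X_*(1)=0$.

**Lemma 3.2.** *There is $\kappa>0$ such that the following hold for all small $\mu$.*

- *$X_*$ is an immersion, and it is injective on $\{|w|\ge1/2\}$.*
- *If two distinct points of $\{|w|\le2\}$ have the same image, then one lies in each of the discs $|w\mp d|<\kappa\mu$.*
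- *$X_*(\{|w|=1\})$ bounds an embedded disc that does not otherwise meet $X_*(\{|w|\le1\})$.*

*Proof.* Fix a large $\Lambda$ and let $\mu\to0$. We describe $X_*$ on four overlapping regions.

(i) On $|w|\ge1/\Lambda$, the spinor converges uniformly to $b+Jb/w$. This is a catenoid with waist $|w|=1$.

(ii) On $\Lambda\mu\le|w|\le1/\Lambda$ we have $w\psi_*=Jb+O(1/\Lambda)$. So $X_*$ is bi-Lipschitz as a function of $1/w$, and $|X_*|$ is comparable to $1/|w|$.

(iii) In the coordinate $w'=w/\mu$, the map $\mu X_*$ converges locally uniformly to the surface with spinor $a^+/(w'-e^{i\omega})+a^-/(w'+e^{i\omega})$. This surface is regular at $w'=\infty$, where it passes through the origin. It is complete, with two embedded ends and total curvature $-4\pi$, so it is a catenoid.

(iv) On $|w\mp d|\le2\kappa\mu$ we have $(w\mp d)\psi_*=a^\pm+O(\kappa)$. So $X_*$ is bi-Lipschitz as a function of $1/(w\mp d)$.

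Two points with the same image are mapped to the same distance from the origin. By (i)–(iv) they therefore lie in a common region on which $X_*$ is injective, with two possible exceptions. They may lie on opposite sides of the waist in (i) and far from it, or in the two different ends in (iv). The first exception does not occur in $\{|w|\ge1/2\}$ or in $\{|w|\le2\}$.

For the last assertion, cap off the annulus $1\le|w|\le2$ of the catenoid in (i) by a nearly flat disc. ∎

These conclusions persist on any fixed disc $|w|\le\Lambda'$ if $b$ is replaced by a nearby holomorphic map $\xi$, and $a^\pm$ by the solution of (3.1) with $b^\pm=\xi(\pm d)$. Indeed, (iv) still holds, and elsewhere the perturbation is $C^1$-small.

### 3.2. Period domination

Give $M$ the conformal structure induced by $Y$, and let $\psi$ and $U$ be as in Section 2.1. Choose a homology basis of smooth curves $\gamma_1,\dots,\gamma_l$ with finitely many intersections, such that every component of their complement meets $\partial M$. Define
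$$\mathcal P(\xi)=\Big(\operatorname{Re}\int_{\gamma_k}q(\xi)\theta\Big)_{k}\in\mathbb R^{3l},\qquad D\xi=\xi_{\bar z}-UJ\xi .$$

**Lemma 3.3.** *For $p>2$, the map $(D,d\mathcal P_\psi):W^{1,p}\to L^p\times\mathbb R^{3l}$ is onto.*

*Proof.* The operator $\partial_{\bar z}$ is onto, so the range is closed and has finite codimension. Suppose that $(\eta,(\lambda_k))$ annihilates the range. Extend $\eta$ by zero beyond $\partial M$. Off the curves it solves the adjoint equation, so it is smooth there and satisfies $|\eta_z|\le C|\eta|$. By Carleman's unique continuation theorem, $\eta=0$ almost everywhere.

It follows that $\lambda_k\cdot q(\psi,\xi)=0$ along $\gamma_k$ for all $\xi\in\mathbb C^2$. Taking $\xi=\psi$ and $\xi=J\psi$ gives $\lambda_k=0$. ∎

Let $G(x,y)$ be a Cauchy kernel for $M$. Thus $G$ is holomorphic off the diagonal, and $G-1/(z(x)-z(y))$ is holomorphic near it. Put
$$T\xi=\frac1\pi\int_MG(\cdot,y)\,U(y)\,J\xi(y)\,dA(y),$$
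where $dA$ is the area form of $|dz|^2$. Then $(T\xi)_{\bar z}=UJ\xi$.

Let $\mathcal C$ be the space of maps $M\to\mathbb C^2$ of Hölder class $C^{0.01}$, and let $\mathcal A\subset\mathcal C$ consist of the holomorphic ones. The map
$$\mathcal F:\mathcal C\times\mathcal A\to\mathcal C\times\mathbb R^{3l},\qquad\mathcal F(\xi,h)=(\xi-T\xi-h,\ \mathcal P(\xi)),$$
vanishes at $(\psi,\psi-T\psi)$. Its differential there is onto. To reach $(f,\lambda)$, use Lemma 3.3 to solve $D\xi'=UJf$ and $d\mathcal P_\psi\xi'=\lambda-d\mathcal P_\psi f$. Then take $\xi=f+\xi'$ and $h=\xi'-T\xi$.

We shall use Graves' theorem [G] in the following form. If a $C^1$ map of Banach spaces has surjective differential at a zero $x_0$, then every sufficiently $C^1$-close map $\mathcal F'$ has a zero within $C\|\mathcal F'(x_0)\|$ of $x_0$.

### 3.3. Proof of Theorem 3.1

We fix a small $\mu$, depending on $Y$ and $\varepsilon$, and then let $\delta\to0$. The constant $C_0$ depends only on $Y$ and $\rho$. Other constants may also depend on $\mu$ and $B$.

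*Step 1: choice of the points.* Cover $E$ by disjoint cells $Q_j$ of diameter at most $C\delta$, each meeting $E$ and containing a disc of radius $\delta$. Choose points $p_j$ successively in the concentric discs of radius $\delta/2$. We require that $p_j$ has distance at least $3c\delta$ from the curves $\gamma_k$, and that for $j\neq k$
$$|\rho(Y(p_j))-\rho(Y(p_k))|\ge\delta^{1.1}\quad\text{whenever }|Y(p_j)-Y(p_k)|\le\delta^{0.97}. \tag{3.4}$$
Since $d(\rho\circ Y)\ne0$ near $E$, condition (3.4) excludes an area at most $C\delta^{-0.06}\delta^{1.1}\delta=o(\delta^2)$. So the choice is possible for a small fixed $c>0$.

Put $m_j=\frac1\pi\int_{Q_j}U\,dA=O(\delta^2)$, and discard the indices with $m_j=0$. Number the remaining points so that $\rho(Y(p_j))$ is nonincreasing in $j$.

*Step 2: replacing $U$ by poles.* Apply Section 3.1 with $b=\psi(p_j)$ and with $e$ the direction of $\nabla\rho$ at $Y(p_j)$. Use the coordinate $w=(z-p_j)/m_j$, and let $p_j^\pm$ be the points $w=\pm d$. For $\xi\in\mathcal C$, let $a_j^\pm(\xi)$ solve (3.1) with $b^\pm=\xi(p_j^\pm)$.

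Let $\vartheta_j$ be a standard cutoff function, equal to $1$ for $|z-p_j|\le c\delta$ and to $0$ for $|z-p_j|\ge2c\delta$. Put
$$T_\delta\xi=\sum_{j,\pm}\Big(G(\cdot,p_j^\pm)-\frac{\vartheta_j}{z-p_j^\pm}\Big)\,m_j\,a_j^\pm(\xi).$$
At distance $t$ from $p_j$, the kernel in parentheses is $O((\delta+t)^{-1})$ and its gradient is $O((\delta+t)^{-2})$. Hence $T_\delta$, like $T$, is bounded from $C^0$ to $C^{0.9}$, uniformly in $\delta$.

By (3.2), $T_\delta\xi$ is a Riemann sum for $T\xi$, up to the displacement $O(\delta^2)$ of the poles. Summing the errors over the cells gives
$$\|(T_\delta-T)\xi\|_\infty\le C\delta^{0.01}\|\xi\|_{\mathcal C},\qquad\|(T_\delta-T)\psi\|_\infty\le C\delta\log(1/\delta).$$
By interpolation, $T_\delta\to T$ in the operator norm on $\mathcal C$, and $\|(T_\delta-T)\psi\|_{\mathcal C}\le C\delta^{0.98}$. Graves' theorem now provides $(\xi,h)$ with
$$\xi=h+T_\delta\xi,\qquad\mathcal P(\xi)=0,\qquad\|\xi-\psi\|_{\mathcal C}\le C\delta^{0.98}.$$

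The spinor
$$\Psi=h+\sum_{j,\pm}G(\cdot,p_j^\pm)\,m_ja_j^\pm(\xi)$$
is meromorphic and equals $\xi$ on the curves $\gamma_k$. On $|z-p_j|\le c\delta$ it equals $\xi+\sum_\pm a_j^\pm/(w\mp d)$, and $\xi$ is holomorphic there. By (3.1) and (2.1), all its real periods vanish.

Let $X=\operatorname{Re}\int q(\Psi)\theta$, normalized to agree with $Y$ at a boundary point. Let $D_j=\{|w|\le1\}$ and $P_j=D_j\setminus\{p_j^\pm\}$.

*Step 3: properties (a)–(c).* Near $p_j$, the map $X/m_j$ is a small perturbation of $X_*$, up to translation. So Lemma 3.2 gives (c), with dividing circle $|w-d|=\kappa\mu$.

Outside the discs $\{|w|<\Lambda\}$ we have $|dX-dY|\le C/\Lambda+o(1)$. Any two points there are joined, outside these discs, by a path of length comparable to the distance of their $Y$-images. So $X$ is a bi-Lipschitz immersion there. On $1\le|w|\le\Lambda'$ it is an embedding by Lemma 3.2. Taking $1\ll\Lambda\ll\Lambda'$ shows that $X|_{M_0}$ is an embedding. This gives (a).

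On the two ends of $P_j$,
$$X=X(c_j)-m_j\operatorname{Re}\frac{q(a_j^\pm)}{w\mp d}+O\big(|m_j|(1+|\log|w\mp d||)\big),$$
where $X(c_j)$ stands for any point of that curve. Therefore
$$X(P_j)\cap B\ \text{ lies within $C\delta^2\log(1/\delta)$ of two planes through $X(c_j)$.} \tag{3.5}$$
The normals of these planes are $n(a_j^\pm)/|a_j^\pm|^2$, which are within $C\delta^{0.98}$ of $e^\pm$ up to sign. At a fixed distance from $X(c_j)$, the normals of $X(P_j)$ converge to these normals. With (3.3), this gives (b).

*Step 4: property (d).* Suppose that $X(P_j)$ meets $X(c_k)$ in $B$, with $k\ne j$. Put $v=Y(p_k)-Y(p_j)$, so that $|v|\ge c\delta$.

Integrate $dX-dY$ along a path in $M_0$ of length $O(|v|)$ that stays at distance $c\delta$ from the other $p_i$. This shows that the vector from $X(c_j)$ to $X(c_k)$ is $v+O(\delta^{0.98}|v|)$. By (3.5), $|e^\pm\cdot v|\le C\delta^{0.98}|v|$ for one choice of sign.

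Since $Y$ is a smooth embedding, $|\nu(p_j)\cdot v|\le C_0|v|^2$. So (3.3) gives
$$|\nabla\rho(Y(p_j))\cdot v|\le C_0\mu|v|^2+C\delta^{0.98}|v|.$$
For small $\mu$, strong convexity of $\rho$ yields
$$C_0^{-1}|v|^2-C\delta^{0.98}|v|\le\rho(Y(p_k))-\rho(Y(p_j))\le C_0|v|^2+C\delta^{0.98}|v|.$$
If $|v|\le\delta^{0.97}$, this contradicts (3.4). So $|v|>\delta^{0.97}$ and the left side is positive. Hence $k<j$. ∎

## 4. A desingularization theorem

**Theorem 4.1 (Desingularization along a closed curve).** *Let $X:M\to(\mathbb R^3,g)$ be a nondegenerate compact minimal immersion, where $g$ is any smooth metric. Let $A_1,A_2$ be disjoint annuli in the interior of $M$ that are embedded by $X$. Suppose that their images meet transversely along one closed curve $\gamma$, the image of their core circles.*

*Then for large $n$ there are minimal immersions $X_n:M_n\to(\mathbb R^3,g)$, where $M_n$ is obtained from $M$ by replacing a neighborhood of the two core circles by $n$ periods of a Scherk tower. They converge smoothly to $X$ away from the core circles. The part of $M_n$ that replaces $A_1\cup A_2$ is embedded, and it converges to $X(A_1\cup A_2)$ in the Hausdorff distance.*

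We construct approximate solutions to arbitrary order by a boundary layer expansion. We then show that sliding the handles along $\gamma$ is their only approximate Jacobi field. The resulting obstruction is removed by choosing a critical point of the area.

### 4.1. Approximate solutions

Cut $M$ along the core circles to obtain a surface $M^\circ$. We call its four new boundary circles the *seams*. Choose coordinates $(y_1,y_2,t)$ near $\gamma$ such that $g=|dy|^2+dt^2+O(|y|)$ and the four half-sheets are $\{y\in\mathbb R_+e_j(\alpha(t))\}$. This can be done smoothly for all immersions $Y$ near $X$, minimal or not. We reparametrize such $Y$ so that the seams stay fixed.

Let $\epsilon=1/n$ and $\varphi\in\mathbb R/2\pi$. Let $T$ be a regular parametrization of the double curve of $Y$ by $\mathbb R/2\pi$. On the quotient of $\mathcal S$ by $n$ periods put $\sigma=\epsilon\zeta+\varphi$ and $r=\epsilon s$, and define
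$$X^0=(0,0,T(\sigma))+\epsilon\,T'(\sigma)\big(x^{\alpha(T(\sigma))}-\zeta e_3\big).$$
On the wings this reads $t=T(\sigma)$ and $y=T'(\sigma)(re_j+\epsilon g_jn_j)$. Multiply $g_j$ by a fixed cutoff function of $r$, and continue the map by $Y$. This gives an immersion $X^0[Y,T]$ of $M_n$. The pair $(\sigma,r)$ serves as coordinates on $M^\circ$ near the seams.

For $v\in C^\infty(M^\circ)$, let $[v]$ equal $\sum_j\chi_jv(\sigma,r)$ on the tower and $v$ elsewhere. Decaying functions of $(\sigma,p)\in S^1\times\mathcal S$ are cut off at a fixed value of $r$. A family of functions on $M_n$ has a *two-scale expansion* if it is asymptotic to
$$\sum_k\epsilon^k([h_k]+f_k),\qquad h_k\in C^\infty(M^\circ),\quad f_k\text{ decaying}.$$
This is meant uniformly, with all derivatives in the metric $\epsilon^{-2}g$ and all powers of $\epsilon\partial_\varphi$. Such families are preserved by these derivatives and by smooth nonlinear operations. To see this, expand $v(\sigma,\epsilon s)$ by Taylor's formula whenever it is multiplied by a decaying function.

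We look for $X_{\epsilon,\varphi}$ as the normal graph of $\epsilon u$ over $X^0[Y,T]$, with $u=[v]+w$ and $w$ decaying. The data $Y,T,v,w$ depend smoothly on $\epsilon$. At $\epsilon=0$ we require $Y=X$, $w=0$, and $v=0$ on the seams. Boundary values are kept fixed. Then
$$\epsilon H\sim\sum_{k\ge1}\epsilon^k([h_k]+f_k). \tag{4.1}$$
There is no term of order $0$, for any $(Y,T)$, because each $\mathcal S_\alpha$ is minimal. Also $h_1=H(X)=0$. The expansion depends smoothly on any additional parameter.

The surfaces form a smooth $2\pi$-periodic family in $\varphi$. On the wings, $\varphi$ enters only through $\zeta=(\sigma-\varphi)/\epsilon$ in the decaying terms. So the normal velocity $Z$ of the family satisfies, with derivatives,
$$Z=T'\nu_3+O(\epsilon s^me^{-s}). \tag{4.2}$$

**Lemma 4.2.** *For every $K$ the data can be chosen so that $H=O(\epsilon^K)$, with all the derivatives above.*

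*Proof.* For a decaying function $f$ put $I(f)=T'^3\int_{\mathcal S/2\pi}f\nu_3$. This is a function of $\sigma$.

We first compute $I(f_1)$ for $Y=X$ and $u=0$. The tower has $n$ periods, of scale $\epsilon T'$. The displacement $O(\epsilon)$ of the wings does not change area to first order, since $X$ is minimal. Hence
$$\operatorname{Area}(X^0[X,T])=\operatorname{Area}(X)+\frac\epsilon{2\pi}\int\mathsf e(\alpha(T))\,T'^2\,d\sigma+o(\epsilon).$$
A variation $\dot T$ has normal velocity $\dot T\nu_3+O(\epsilon)$. Comparing with the first variation formula gives
$$I(f_1)=\big(\mathsf e(\alpha(T))\,T'^2\big)'. \tag{4.3}$$
By Lemma 2.2(1), this formula remains true for general $u$. Since $\mathsf e<0$, we can choose $T$ at $\epsilon=0$ so that $\mathsf eT'^2$ is a nonzero constant $c_*$.

We now prove by induction on $k\ge1$ that we can arrange
$$h_i=0\ \ (i\le k),\qquad f_i=0\ \ (i<k),\qquad I(f_k)=0 .$$
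The case $k=1$ has just been proved. Assume the statement for $k$.

*The inner correction.* By Lemma 2.2(1), solve $T'^{-2}L_\alpha u_*=-f_k$ with $u_*=\sum\chi_j(A_js+B_j)+w_*$.

*The outer correction.* Choose $\tilde v\in C^\infty(M^\circ)$ with $\tilde v=0$ and $\partial_r\tilde v=A_j$ on the $j$-th seam. Choose its higher normal derivatives so that $L\tilde v+h_{k+1}$ vanishes to infinite order on the seams. This is a formal Cauchy problem, solved by Borel's lemma. The section $L\tilde v+h_{k+1}$ is then smooth on the uncut surface $M$. By nondegeneracy there is a smooth $\beta$ on $M$ with $L(\beta+\tilde v)=-h_{k+1}$. We take both $\beta$ and $\tilde v$ to vanish on $\partial M$.

Let $\tilde B\in C^\infty(M^\circ)$ extend the $B_j$ and vanish near $\partial M$. Displace $Y$ by $\epsilon^k\beta$, and add
$$\epsilon^{k-1}[\tilde v]+\epsilon^k([\tilde B]+w_*)$$
to $u$. On the wings this removes $h_{k+1}$. At a fixed point of $\mathcal S$, the addition to $u$ is $\epsilon^ku_*+O(\epsilon^{k+1})$. The change of $Y$ affects (4.1) only at order $k+1$, because the term of order $0$ vanishes for every $Y$. So $f_k$ is removed as well.

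*The spacing of the handles.* The area is periodic in $\varphi$, so $\int_0^{2\pi}\!\int HZ\,dA\,d\varphi=0$. The leading term of this identity says that $I(f_{k+1})$ has mean zero.

Replace $T(\sigma)$ by $T(\sigma+\epsilon^k\phi(\sigma))$. This preserves what has been achieved. By (4.3) it changes $I(f_{k+1})$ by $2c_*\phi''$. A suitable periodic $\phi$ therefore gives $I(f_{k+1})=0$. ∎

Differentiating $H=O(\epsilon^K)$ in $\varphi$ gives $LZ=O(\epsilon^{K-1})$.

### 4.2. The linear estimate

**Proposition 4.3.** *Let $K\ge30$. For small $\epsilon$ and all $\varphi$, every $u\in H^2\cap H^1_0(M_n)$ orthogonal to $Z$ in $L^2$ satisfies $\|Lu\|_{L^2}\ge\epsilon^{20}\|u\|_{L^2}$.*

*Proof.* Suppose that, along a sequence $\epsilon\to0$, we have $u\perp Z$, $\|u\|_{L^2}=1$ and $\|Lu\|_{L^2}\le\epsilon^{20}$. Let $Q$ be the quadratic form of $-L$. Put $R=\log^2\epsilon$, so that $e^{-R}$ is smaller than every power of $\epsilon$. We call $\{s\le R\}$ the tower and its complement the outer region $O$.

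*Step 1: the cells.* By (4.2), the nodal lines of $Z$ cut the tower into $2n$ cells $C_k$. After rescaling, $C_k$ is identified with a model cell truncated at $s=R$. Under this identification the metrics differ by $O(\epsilon s^m)$, and the potentials of the Jacobi operators differ by $O(\epsilon s^me^{-s}+\epsilon^2)$.

Let $Q_k$ be the part of $Q$ on $C_k$. In the rescaled metric put
$$\|v\|_k^2=\int_{C_k}|\nabla v|^2+e^{-s}v^2 .$$
Integration along the wings gives $\int_{\{s=s_0\}}v^2\le Cs_0\|v\|_k^2$. We claim that
$$|Q_k(\nu_i,v)|\le C\epsilon\|v\|_k\quad(i=1,2), \tag{4.4}$$
$$Q_k(v)+C\,Q_k(v,Z)^2\ge c\|v\|_k^2\quad\text{if }v\perp\nu_1,\nu_2,\nu_3, \tag{4.5}$$
where orthogonality refers to $\|\cdot\|_k$. The first estimate follows from Lemma 2.2(2) and the decay of $\nabla\nu_i$.

If the second failed, we would get a sequence with $\|v\|_k=1$, $\limsup Q_k(v)\le0$ and $Q_k(v,Z)\to0$. The terms without derivatives converge, by the bound on $\int_{\{s=s_0\}}v^2$. So the weak limit vanishes by Lemma 2.2(2). But then $Q_k(v)\to1$, a contradiction.

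*Step 2: an energy inequality.* On $C_k$ write
$$u=a_k\cdot(\nu_1,\nu_2)+\phi_kZ+\eta_k,\qquad a_k\in\mathbb R^2,\quad\phi_k\in\mathbb R,\quad\eta_k\perp\nu_1,\nu_2,\nu_3 .$$
Elliptic estimates bound $|a_k|$, $|\phi_k|$ and $\|\eta_k\|_k$ by $C/\epsilon$.

The function $Z$ vanishes on the walls between the cells and is negligible at $s=R$. So Green's formula shows that $Q_k(u,Z)$ and $Q_k(Z,Z)$ are $O(\epsilon^{20})$. Therefore $Q_k(u)=Q_k(u-\phi_kZ)+O(\epsilon^{18})$. By (4.4) we also have $Q_k(\eta_k,Z)=O(\epsilon|a_k|+\epsilon^{19})$. Now (4.4) and (4.5) give
$$Q_k(u)\ge c\|\eta_k\|_k^2-C\epsilon|a_k|^2-C\epsilon^{18}.$$
Sum over $k$ and use $Q(u)=O(\epsilon^{20})$. We obtain
$$\mathcal N^2:=\|u\|^2_{H^1(O)}+\sum_k\big(\|\eta_k\|_k^2+\epsilon|a_k|^2\big)\le C\Big(\|u\|_{L^2(O)}^2+\epsilon\sum_k|a_k|^2+\epsilon^{17}\Big). \tag{4.6}$$

*Step 3: neighboring cells.* Compare the two traces of $u$ on a fixed compact arc of the wall between $C_k$ and $C_{k+1}$. There $Z=0$, and $\nu_1,\nu_2$ are linearly independent. This bounds $|a_k-a_{k+1}|$.

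Next test $Lu$ against a fixed bump function $\vartheta$ centered on that arc. The $Z$-terms contribute $(\phi_k-\phi_{k+1})\int_{\rm wall}\vartheta\,\partial_nZ$, and this integral is bounded away from zero. The $a$-terms are controlled by (4.4). Together these give
$$|a_k-a_{k+1}|+|\phi_k-\phi_{k+1}|\le C\big(\|\eta_k\|_k+\|\eta_{k+1}\|_{k+1}+\epsilon|a_k|+\epsilon|a_{k+1}|+\epsilon^{18}\big). \tag{4.7}$$
Hence $|\phi_k-\phi_0|\le C\epsilon^{-1/2}(\mathcal N+\epsilon^{17})$, and so $\|u-\phi_0Z\|_{L^2}\le C(\mathcal N+\epsilon^{17})$. Since $u\perp Z$, it follows that $\mathcal N\ge c$.

Divide $u$ by $\mathcal N$. Then $\mathcal N=1$ and $\|u\|_{L^2}\le C$. Since $\|Z\|_{L^2}$ is comparable to $\epsilon^{1/2}$, we also have $|\phi_k|\le C\epsilon^{-1/2}$.

*Step 4: the limit.* The outer regions converge to $M^\circ$. Along a subsequence, $u|_O$ converges to some $u_\infty$, weakly in $H^1$ and strongly in $L^2$. The traces on $\{s=R\}$ converge in $L^2(d\sigma)$.

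On the $j$-th wing this trace differs from the step function $a_k\cdot n_j$ by $O(\sqrt{\epsilon R})$ in $L^2(d\sigma)$. So the step function $a_k$ converges in $L^2$ to a normal vector field along $\gamma$. The four traces of $u_\infty$ are its components along the $n_j$. They therefore match across the seams, and $u_\infty\in H^1_0(M)$. By (4.6), $u_\infty\ne0$.

*Step 5: the limit is a Jacobi field.* This is clear away from the seams. Let $W$ be a smooth vector field supported near $\gamma$, and put $w=\langle W,\nu\rangle$. By transversality, every test section supported near the core circles of $M$ has this form. On $M_n$ we have
$$\int u\,Lw=\int w\,Lu\to0,\qquad Lw=2\langle\nabla W,\nabla\nu\rangle+O(1).$$
The integral over $O$ tends to $\int_Mu_\infty Lw$. The bounded term contributes $o(1)$ on the tower, whose area tends to zero.

What remains is $\epsilon\sum_k\int_{C_k}u\,\langle W_k,\nabla\nu\rangle+o(1)$, computed on the model cells. Here the $W_k$ are bounded constant matrices with $W_{k+1}-W_k=O(\epsilon)$. The terms $\eta_k$ contribute $O(\epsilon^{1/2})$.

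For a constant vector $a$ and a constant matrix $W_0$, the function $(a\cdot\nu)\langle W_0,\nabla\nu\rangle$ is odd under $x\mapsto-x$. So its integrals over two adjacent cells cancel. By (4.7), the other terms therefore contribute at most
$$C\epsilon\sum_k\big(|a_k-a_{k+1}|+|\phi_k-\phi_{k+1}|+\epsilon|a_k|+\epsilon|\phi_k|\big)=O(\epsilon^{1/2}).$$
Thus $Lu_\infty=0$ on $M$, which contradicts nondegeneracy. ∎

### 4.3. Proof of Theorem 4.1

Since $LZ=O(\epsilon^{K-1})$, Proposition 4.3 shows that the self-adjoint compression of $L$ to $Z^\perp$ is invertible. The surfaces have bounded geometry in the metric $\epsilon^{-2}g$. By Schauder estimates, the inverse from $C^{0,1/2}$ to $C^{2,1/2}$ has norm at most $\epsilon^{-m}$, where $m$ is independent of $K$. The nonlinear terms in the mean curvature of a small normal graph obey bounds of the same kind.

Take $K$ large. The contraction principle gives a small $u_\varphi\perp Z$, vanishing on the boundary, whose normal graph satisfies
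$$H=\lambda(\varphi)Z.$$
By uniqueness, $u_\varphi$ is smooth and periodic in $\varphi$. Both $u_\varphi$ and $\partial_\varphi u_\varphi$ are $O(\epsilon^{10})$ in $C^2$.

Choose $\varphi$ to be a critical point of the area of this graph. The first variation formula gives
$$0=\lambda(\varphi)\int Z\,\big(Z+O(\epsilon^2)\big).$$
Since $\int Z^2$ is comparable to $\epsilon$, we get $\lambda(\varphi)=0$. So the graph is minimal.

Near $\gamma$ it is close, at scale $\epsilon$, to embedded Scherk towers. Farther out it consists of graphs of size $O(\epsilon)$ over four diverging half-sheets. This gives embeddedness and convergence. ∎

### 4.4. Joining two embedded pieces

**Corollary 4.4.** *Let $a<a'$, and let $X:M\to\Omega_{a'}$ be a proper minimal immersion. Let $M_1,M_2\subset M$ be closed subsurfaces that meet only along common boundary circles, and whose boundaries are compact and mapped into $\Omega_a$. Assume that:*

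- *$X$ is injective on each $M_i$, and $M_1$ is orientable;*
- *no point of $\partial M_1\cup\partial M_2$ has the same image as another point of $M'=M_1\cup M_2$.*

*Then a perturbation, followed by Scherk surgery along the double curves of $M'$, gives a proper minimal immersion into $\Omega_a$ in which the part replacing $M'$ is embedded. This part lies arbitrarily close to $X(M')$. Away from the double points of $X|_{M'}$, the new immersion is arbitrarily close to $X$ in the smooth topology.*

*Proof.* By Lemma 2.1 we may assume that $M_1$ and $M_2$ cross transversely over a slightly smaller domain $\Omega_{a''}$, where $a''>a$. We choose its boundary transverse to the surface and to the double curves. There are no triple points in $M'$. So the double curves are finitely many disjoint circles and arcs, and the arcs end on $\partial\Omega_{a''}$. We treat them one at a time, shrinking the domain slightly each time.

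Along a circle the sheet in $M_1$ is two-sided, and hence so is the other. So Theorem 4.1 applies after a thin collar is removed.

An arc is first prolonged slightly, and then closed up outside $\overline\Omega_{a''}$ to an embedded circle. Prolong the two sheets to transverse strips along this circle, twisted so that each closes up to an annulus. Choose coordinates $(t,y_1,y_2)$ in which the strips are $\{y_1=0\}$ and $\{y_2=0\}$. Add to the Euclidean metric the tensor
$$y_1f_1(t,y_2)\,dy_2^2+y_2f_2(t,y_1)\,dy_1^2 .$$
The first variation of the area of $\{y_1=0\}$ does not involve the coefficient of $dy_1^2$. It depends on $f_1$ through a nonvanishing multiple of $f_1$. The same holds with the indices exchanged.

So we can choose $f_1$ and $f_2$ to make both strips minimal, and they vanish where the strips were already minimal. After narrowing the strips and cutting off, we get a metric $g$ that is Euclidean near $\overline\Omega_{a''}$. Remove a thin collar, apply Theorem 4.1, and restrict to a slightly smaller domain. ∎

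## 5. Complete embedded minimal surfaces in convex domains

**Lemma 5.1.** *Let $a<b$, and suppose that $\lambda\le\operatorname{Hess}\rho\le\Lambda$ on $\overline\Omega_b$ with $\lambda>0$. Every nonempty properly embedded minimal surface $\Sigma\subset\Omega_a$ can be approximated, on compact subsets of $\Omega_a$, by properly embedded minimal surfaces $\Sigma'\subset\Omega_b$ with the following property. Every path in $\Sigma'$ from $\{\rho=a\}$ to $\{\rho=(a+b)/2\}$ has length greater than*
$$\ell=\frac{\sqrt{\lambda(b-a)}}{5\Lambda}.$$

*Proof.* *Step 1: a smooth extension.* Choose $a_1<a_2<a$ close to $a$, with $a_1$ a regular value of $\rho|_\Sigma$. Let $\Pi$ be a plane tangent to a level set of $\rho$ between $a_1$ and $a_2$.

The set $\Sigma\cap\{\rho=a_1\}$ is a system of disjoint circles on a sphere. Band sums turn it into a single circle, and an isotopy moves that circle to $\Pi\cap\{\rho=a_2\}$. Perform these moves as $\rho$ increases from $a_1$ to $a_2$, and continue by a large annulus in $\Pi$.

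This extends $\Sigma\cap\overline\Omega_{a_1}$ to a connected embedded orientable surface $Y$ whose boundary lies outside $\overline\Omega_{b+1}$. In $\{a_1\le\rho\le a_2\}$, the only critical points of $\rho|_Y$ are the saddles of the band sums. As the local model of each saddle we use a small piece of a catenoid, tangent to the level set and more strongly curved than it. Then $Y$ satisfies the hypotheses of Theorem 3.1, with $Y(E)\subset\{a_1\le\rho\le a_2\}$.

*Step 2: tangential ends.* Apply Theorem 3.1 with $B\supset\overline\Omega_{b+1}$ and with $\varepsilon$ small. Restrict the resulting immersion $X$ to the preimage of $\Omega_{b+1}$. By (b), the pieces $P_j$ avoid any prescribed compact subset of $\Omega_{a_1}$. By (a), $X$ approximates $\Sigma$ there.

Let $S=\{a\le\rho\le(a+b)/2\}$, and let $W$ be the intersection of $S$ with the image of $X$. This is a finite union of smooth pieces. Each is $C^1$-close to a plane tangent to a level set of $\rho$ at a point $x$ with $\rho(x)$ near $a$.

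For $y\in S$ on such a plane we have $\lambda|y-x|^2\le2(b-a)$. The tangential gradient of $\rho$ at $y$ is at most $\Lambda|y-x|$. Hence the tangential gradient of $\rho$ on every piece is at most $2\Lambda\sqrt{(b-a)/\lambda}$.

A rectifiable path in $W$ is tangent to one of the pieces at almost every time. So a path in $W$ that crosses $S$ has length at least $\frac54\ell$, however often it changes sheets. By the Arzelà–Ascoli theorem, every path that crosses $S$ within a sufficiently small neighborhood of $W$ has length greater than $\ell$.

*Step 3: removing the intersections.* We apply Corollary 4.4 finitely many times to the whole immersed surface, on domains decreasing from $\Omega_{b+1}$ to $\Omega_b$. Each application is so close to the preceding surface that the embeddedness and disjointness conditions already obtained persist.

First apply it to the two parts of each $P_j$ given by (c). This makes every $P_j$ embedded. Together with the disc in (c), the new $P_j$ is a properly embedded surface in a convex domain, so it is orientable.

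Now put $C_0=M_0$. Suppose that $C_{j-1}$ is an embedded part of the surface with boundary $c_j\cup\dots\cup c_N$, obtained from $M_0\cup P_1\cup\dots\cup P_{j-1}$. By (d), the image of $P_j$ misses that of $c_k$ for $k>j$. By (c) and the embeddedness of $C_{j-1}$, the circle $c_j$ contains no double point of $C_{j-1}\cup P_j$. So Corollary 4.4 applies with $M_1=P_j$ and $M_2=C_{j-1}$, and it yields an embedded part $C_j$.

The surface $\Sigma'=C_N$ is properly embedded in $\Omega_b$. All the surgeries take place near the pieces $P_j$, so $\Sigma'$ approximates $\Sigma$. Its intersection with $S$ lies arbitrarily close to $W$. The length estimate follows from Step 2. ∎

**Proof of Theorem 1.1.** Divide each interval $[a+i,a+i+1]$, $i\ge0$, into $N_i$ equal parts. The numbers $\ell$ of Lemma 5.1 for these parts add up to at least $c_i\sqrt{N_i}$, where $c_i>0$ does not depend on $N_i$. Choose $N_i$ so that this sum exceeds $1$. We obtain a sequence $a=a_0<a_1<\cdots\to\infty$ whose associated numbers satisfy $\sum_j\ell_j=\infty$.

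Starting from the given surface, apply Lemma 5.1 repeatedly. This gives properly embedded minimal surfaces $\Sigma_j\subset\Omega_{a_j}$. Choose the approximations so close that the $\Sigma_j$ converge smoothly, with multiplicity one on compact subsets of $\Omega$, to a properly embedded minimal surface $\Sigma_\infty\subset\Omega$ that approximates the given one.

By the Arzelà–Ascoli theorem, each strict length estimate persists on all sufficiently close surfaces. So we may also arrange that every path in $\Sigma_\infty$ crossing the shell $\{a_j\le\rho\le(a_j+a_{j+1})/2\}$ has length at least $\ell_j$.

A divergent path in $\Sigma_\infty$ leaves every compact subset of $\Omega$. It therefore crosses all but finitely many of these disjoint shells, and its length is infinite. Hence $\Sigma_\infty$ is complete. ∎
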